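# Absolutely continuous spectrum of the square Fibonacci Hamiltonian for every small coupling and every phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square Fibonacci Hamiltonian has purely absolutely continuous spectrum for all sufficiently small couplings, equal or not, and for all phases. In particular, no exceptional set of couplings is needed in the theorem of Damanik, Gorodetski and Solomyak on the density of states. The result follows from a convolution theorem for one-dimensional Fibonacci spectral measures that holds at every coupling. Its starting point is a two-sided formula for the local distribution of these measures.

## 1. Introduction

Let $\eta$ be a compactly supported probability measure on $\mathbb R$. Whether convolution with $\eta$ smooths another measure depends on how its mass is spread at small scales. We write $d_*(\eta)$ for the supremum of those $s\ge0$ with the following property: for $\eta$-a.e. $x$ and every $c>0$,
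$$\eta(B(x,r))\le (r/r')^s\,\eta(B(x,r'))\qquad\text{whenever $r'$ is small enough and } r\le r'^{\,1+c}.$$
If $\eta$ is exact dimensional, $d_*(\eta)$ is its dimension.

We study the spectral measures of the Fibonacci Hamiltonian
$$(H_{\lambda,\omega}\psi)(j)=\psi(j+1)+\psi(j-1)+\lambda\chi_{[1-\alpha,1)}(j\alpha+\omega \bmod 1)\psi(j),$$
where $\lambda>0$, $\omega\in\mathbb T$, $\alpha=1/\varphi$ and $\varphi=(1+\sqrt5)/2$. Its spectrum $\Sigma_\lambda$ is a Cantor set of measure zero [S89]. Let $\mu_{\lambda,\omega}$ be the mean of the spectral measures of $\delta_0$ and $\delta_1$. The density of states is $\nu_\lambda=\int\mu_{\lambda,\omega}\,d\omega$. The *square Fibonacci Hamiltonian* is
$$H^{(2)}=H_{\lambda_1,\omega_1}\otimes I+I\otimes H_{\lambda_2,\omega_2}\quad\text{on }\ell^2(\mathbb Z^2).$$
It is purely absolutely continuous if and only if $\mu_{\lambda_1,\omega_1}*\mu_{\lambda_2,\omega_2}$ is absolutely continuous.

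### 1.1. Absolutely continuous spectrum: weak coupling

The spectrum of $H^{(2)}$ is an interval at weak coupling [DG11] and has measure zero at strong coupling [DEGT]. Damanik, Gorodetski and Solomyak [DGS] proved that its density of states $\nu_{\lambda_1}*\nu_{\lambda_2}$ is absolutely continuous for almost every pair of small couplings, and asked whether the exceptional set can be removed. Their argument varies one coupling while the other is fixed, so it says nothing about $\lambda_1=\lambda_2$. The density of states also does not determine the spectral type. We settle both the question about the exceptional set and the spectral type.

**Theorem 1.1.**
1. *There is $\lambda_*>0$ such that $H^{(2)}$ has purely absolutely continuous spectrum for all $\lambda_1,\lambda_2\in(0,\lambda_*)$ and all $\omega_1,\omega_2$.*
2. *For every $\lambda_2>0$ there is $\lambda_*(\lambda_2)>0$ such that the same holds for all $\lambda_1\in(0,\lambda_*(\lambda_2))$ and all phases.*

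Averaging over the phases gives:

**Corollary 1.1.** *The measure $\nu_{\lambda_1}*\nu_{\lambda_2}$ is absolutely continuous for all $\lambda_1,\lambda_2\in(0,\lambda_*)$.*

**Remark 1.1.** Absolute continuity survives further convolutions. So Theorem 1.1 holds for the separable operator on $\mathbb Z^d$, $d\ge2$, as soon as two of the couplings are small. The constant $\lambda_*$ comes from a compactness argument and is not explicit.

### 1.2. A convolution theorem: arbitrary coupling

**Theorem 1.2.** *Let $\lambda>0$ and $\omega\in\mathbb T$, and let $\eta$ be any compactly supported probability measure on $\mathbb R$. If $d_*(\mu_{\lambda,\omega})+d_*(\eta)>1$, then $\mu_{\lambda,\omega}*\eta$ is absolutely continuous.*

**Remark 1.2.** The threshold is optimal when both measures are exact dimensional, since the convolution is then singular if the dimensions sum to less than one. We do not prove exact dimensionality of $\mu_{\lambda,\omega}$, and we do not locate the transition at intermediate coupling.

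Two recent works are close to ours. Algom, Rodriguez Hertz and Wang [ARW] prove absolute continuity of convolutions for prescribed pairs of fractal measures, without averaging over a parameter. Leclerc [Le] proves power Fourier decay of $\nu_\lambda$ for small $\lambda$, using that $\nu_\lambda$ comes from an equilibrium state. The measures $\mu_{\lambda,\omega}$ have a different structure: their local masses are norms of non-stationary matrix products.

### 1.3. Ideas of the proof, novelty

Li, You and Zhou [LYZ] determined the local distribution of absolutely continuous quasi-periodic spectral measures. Building on [JL, KKL, AJ], they compute Gram matrices of solutions in a renormalized frame and obtain two-sided bounds on the Borel transform. They then pass to a lower bound on the measure by a *dislocation* of the scale. We carry this idea over to singular spectrum, with the trace map in place of almost reducibility. The resulting formula (Proposition 3.1) is matrix valued and exact up to constants.

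We cut $\mu_{\lambda,\omega}$ into small pieces and prove two facts.

- The *shape* of a piece is controlled by the last few symbols of its trace map itinerary (Proposition 3.2).
- Given these symbols, the *length* of the piece is almost uniformly distributed at very fine resolution (Proposition 4.1).

The lengths then replace the random parameter in Kaufman's Fourier proof of Marstrand's projection theorem.

The second fact rests on the nonlinearity of the trace map. As in [Le], following [HK, TZ], we detect it through the temporal distance function and the Anosov cocycle at a periodic orbit. The relevant coefficient is computed in closed form in Appendix A. Since we control the spectral measure only through inequalities, we conclude with the flattening theorem of [RS] instead of a spectral gap estimate.

## 2. Preliminaries

Until Section 6 we fix $\lambda>0$ and write $\Sigma=\Sigma_\lambda$, $\mu=\mu_{\lambda,\omega}$. The constants $C$, $c$, $\theta\in(0,1)$ and those implicit in $\lesssim$ and $\approx$ may change from line to line. They may depend on $\lambda$ but not on $\omega$. We put $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$.

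### 2.1. Blocks and the trace map

Let $s_0=0$, $s_1=1$, $s_{n+1}=s_ns_{n-1}$. For each $n\ge1$ the potential splits into words $s_n$ and $s_{n+1}$, called *$n$-blocks*. Each $(n+1)$-block is an $n$-block $s_{n+1}$ or a union $s_{n+1}s_n$ of two $n$-blocks [DL]. Let $\mathcal B_n$ be the $n$-block containing the site $1$. The *initial datum* of a solution $\psi$ on a block $[j+1,j']$ is $(\psi(j+1),\psi(j))$.

Let $M_n(z)$ be the transfer matrix of $s_n$, so that $M_{n+1}=M_{n-1}M_n$. Put $x_n=\frac12\operatorname{tr}M_n$ and $p_n=(x_{n+2},x_{n+1},x_n)$. Then $p_{n+1}=Tp_n$, where $T(x,y,z)=(2xy-z,x,y)$, and $p_n$ lies on
$$S_\lambda=\{x^2+y^2+z^2-2xyz=1+\lambda^2/4\}.$$
The commutator of $M_n$ and $M_{n+1}$ has trace $2+\lambda^2$. The map $T$ changes the sign of an analytic area form on $S_\lambda$. We use three known results.

- $E\in\Sigma$ if and only if $(p_n(E))_{n\ge0}$ is bounded. In that case $|x_n|\le1+\lambda/2$, and no two consecutive $|x_n|$ exceed $1$ [S87].
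- The set $\Omega_\lambda\subset S_\lambda$ of real points with bounded full orbit is a locally maximal, transitive, hyperbolic Cantor set [Cas, DG09, Can].
- The curve $E\mapsto p_0(E)$ is transversal to the stable manifolds of $\Omega_\lambda$ [DGY].

### 2.2. Hyperbolic coding

We recall the standard consequences of the graph transform and bounded distortion (see [PT]).

Code $\Omega_\lambda$ by a transitive subshift of finite type whose symbols are small Markov rectangles. For each symbol choose a real analytic chart $(\xi,\zeta)$ with axes close to the unstable and stable directions. The chart extends to a complex bidisc much larger than the rectangle. The map $T$ contracts horizontal graphs $\zeta=\gamma(\xi)$, and $T^{-1}$ contracts vertical graphs $\xi=\kappa(\zeta)$. Because area is preserved up to sign, stable contraction and unstable expansion along an orbit are reciprocal up to a bounded factor.

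There is $n_0\ge4$ such that $\Sigma$ is a finite disjoint union of clopen pieces of the following kind. The itinerary of $(p_n(E))_{n\ge n_0}$ maps each piece bijectively onto the admissible sequences with a given first symbol. A *word $w$ of level $n$* consists of a piece and admissible symbols at times $n_0,\dots,n$. Let $I_w\subset\Sigma$ be the corresponding set of energies.

There is a univalent map $z_w$ on the $\xi$-disc, real on the reals, whose image contains $I_w$ and for which $p_n(z_w(\xi))=(\xi,\gamma_w(\xi))$. Put
$$D(w)=1/|z_w'(0)|,\qquad \chi_w=(z_w-z_w(0))/z_w'(0),$$
and write $D_n=D_n(E)=D(w)$ for $E\in I_w$. For a finite admissible string $u$, let $\Lambda(u)$ be the largest unstable expansion along an orbit segment with itinerary $u$. Then $\|\partial_Ep_n\|\approx D_n$, and
$$\operatorname{diam}I_w\approx D(w)^{-1}\lesssim\operatorname{dist}(I_w,\Sigma\setminus I_w),\quad D(wu)\approx D(w)\Lambda(u),\quad \theta^{-|u|}\lesssim\Lambda(u)\lesssim C^{|u|}.\tag{2.1}$$
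If $w$ and $w'$ share their last $l$ symbols, then
$$\gamma_w-\gamma_{w'}=O(\theta^l),\qquad \chi_w-\chi_{w'}=O(\theta^l).\tag{2.2}$$

### 2.3. Frames

A pair in $\mathrm{SL}(2,\mathbb C)$ with commutator trace $2+\lambda^2$ is irreducible. It is therefore determined up to conjugacy by its traces, and real traces are realized by a real pair. In each chart choose an analytic family $(A(p),B(p))$, real for real $p$, such that $AB$, $B$, $A$ have half-traces $p$. There is a matrix $\Phi_n(z)$ of determinant $\pm1$, holomorphic on the image of $z_w$ and real for real $z$, with
$$\Phi_n^{-1}M_n\Phi_n=A(p_n),\qquad \Phi_n^{-1}M_{n+1}\Phi_n=B(p_n).$$
Let $\Pi_n(z)$ send $v$ to $(\psi(1),\psi(0))$, where $\psi$ is the solution with initial datum $\Phi_nv$ on $\mathcal B_n$. Put $\Pi_{k,n}=\Pi_k^{-1}\Pi_n$.

The matrix $\Pi_{n,n+1}$ equals $\Phi_n^{-1}\Phi_{n+1}$ or $B(p_n)\Phi_n^{-1}\Phi_{n+1}$, the choice depending only on $\omega$ and $n$. Up to sign it is a bounded analytic function of $p_n$, determined by this choice and by the symbols at times $n$ and $n+1$.

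### 2.4. Flattening

Let $\varrho$ be a probability measure whose support has diameter $\rho\in(0,\infty)$. Call $\varrho$ *$Q$-perfect* if
$$\varrho(B(t,r))\le(1-1/Q)\,\varrho(B(t,Qr))\qquad\text{for all $t$ and all } r\le\rho/Q.$$
For a probability measure $\sigma$ put $\|\sigma\|_R=R\sum_I\sigma(I)^2$, summed over a grid of intervals of length $1/R$.

Rossi and Shmerkin [RS] deduce the following from the inverse theorem of [Sh]; see also [Kh]. Given $Q$ and $\varepsilon>0$, there is $\delta>0$ such that for all large $R$, all $Q$-perfect $\varrho$ with $\rho=1$, and all $\sigma$ supported in a fixed bounded interval, either $\|\sigma\|_R\le R^\varepsilon$ or $\|\sigma*\varrho\|_R\le R^{-\delta}\|\sigma\|_R$. Applying this to successive convolution powers of $\varrho$ and rescaling gives the form we need.

**Theorem 2.1.** *For all $Q$ and $\varepsilon>0$ there are $K$ and $C$ such that every $Q$-perfect $\varrho$ satisfies*
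$$\int_{|\tau|\le R}|\hat\varrho(\tau)|^K\,d\tau\le C\rho^{-1}(1+\rho R)^\varepsilon\qquad(R\ge1).$$

## 3. Exact local distribution of the spectral measure

### 3.1. Gram matrices

**Lemma 3.1.** *Let $w$ have level $n$ and let $E\in I_w$.*
1. *On any $n$-block, the solution with initial datum $\Phi_nv$ has squared norm $\approx D_n\|v\|^2$.*
2. *$\|\Pi_{k,n}\|^2\lesssim\theta^{n-k}D_n/D_k$ for $n_0\le k\le n$.*
3. *If $|z-E|\le c/D_n$, then (1) holds at $z$, and $\Pi_n(z)=\Pi_n(E)(I+O(|z-E|D_n))$.*

*Proof.* Let $Q_n$ be the Gram matrix of $s_n$ in the frame $\Phi_n$, and let $Z_n=\|Q_n\|$. Consecutive frames differ by bounded matrices and $s_{n+1}=s_ns_{n-1}$, so $Z_{n+1}\approx Z_n$.

The word $s_{n+3}=s_{n+1}s_ns_{n+1}$ contains disjoint copies of $s_n$ with initial data $v$, $Bv$, $ABv$. By irreducibility and compactness, these vectors span $\mathbb R^2$ uniformly for $\|v\|=1$. Hence $Q_{n+3}\gtrsim Z_nI$, and so $Q_n\approx Z_nI$.

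Differentiating the product of one-step matrices gives
$$2x_n'=\pm\operatorname{tr}(AJQ_n)=\pm\operatorname{tr}\big((A-x_nI)JQ_n\big).$$
Thus $D_n\lesssim Z_n$. If $|x_n|\le1$, the symmetric matrix $(A-x_nI)J$ has determinant $1-x_n^2\ge0$, so it is semidefinite. Its norm is $\gtrsim1$ by irreducibility, and therefore $|x_n'|\gtrsim Z_n$. This case occurs at $n$ or at $n+1$. Hence $Z_n\approx D_n$, which proves (1).

The block $\mathcal B_{k+2}$ contains a $k$-block other than $\mathcal B_k$. By (1), every solution has comparable norms on these two $k$-blocks. So $\|\psi\|^2_{\mathcal B_k}\le\theta\|\psi\|^2_{\mathcal B_{k+2}}$. Iterating and using (1) gives (2).

For (3), let $Y_j(z)$ be the transfer matrix over the first $j$ sites of a block, and let $r_j$ be the first row of $Y_{j-1}(E)\Phi_n(E)$. In the frame $\Phi_n(E)$, the matrix $Y_j(E)^{-1}Y_j(z)$ is a product of factors $I\pm(z-E)Jr_i^Tr_i$, and $\sum\|r_i\|^2\approx D_n$. So it equals $I+O(|z-E|D_n)$. Taking $j$ to be the length of the block gives the same estimate for $\Phi_n(E)^{-1}\Phi_n(z)$. Both assertions follow. ∎

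Let $\mathcal O_w$ be the complex $c/D(w)$-neighbourhood of $I_w$, with $c$ small enough for Lemma 3.1(3).

### 3.2. Two-sided bounds and dislocation

Let $\boldsymbol\mu$ be the $2\times2$ matrix spectral measure of $(\delta_1,\delta_0)$, so that $\mu=\frac12\operatorname{tr}\boldsymbol\mu$.

**Proposition 3.1.** *For every $\omega$, every $w$ of level $n$ and every $E\in I_w$,*
$$\boldsymbol\mu(I_w)\approx \Pi_n(E)\Pi_n(E)^T/D_n$$
*as quadratic forms.*

*Proof.* Identify $f=(f_1,f_0)\in\mathbb R^2$ with $f_1\delta_1+f_0\delta_0$, and let $\mu_f$ be its spectral measure. For $z\in\mathcal O_w\setminus\Sigma$, put $\psi=(H-z)^{-1}f$. On $j\ge1$ and on $j\le0$, $\psi$ agrees with solutions $\psi_+$ and $\psi_-$ of the homogeneous equation. Write their initial data on $\mathcal B_n$ as $\Phi_nv_\pm$. The equations at the sites $0$ and $1$ give
$$v_+-v_-=\pm J\Pi_n^Tf,\qquad \langle f,\psi\rangle=f^T\Pi_nv_-+f_0f_1.\tag{3.1}$$

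Take $z=E+i\epsilon$ with $\epsilon=c/D_n$. Lemma 3.1, applied to the two neighbours of $\mathcal B_n$, gives
$$\|v_+\|^2+\|v_-\|^2\lesssim\epsilon\|\psi\|^2=\operatorname{Im}\langle f,\psi\rangle\le\|\Pi_n^Tf\|\,\|v_-\|.$$
Together with (3.1), this yields $\operatorname{Im}\langle f,\psi\rangle\approx\|\Pi_n(E)^Tf\|^2$. In other words,
$$\int\frac{\epsilon^2\,d\mu_f(E')}{(E'-E)^2+\epsilon^2}\approx P_n:=\frac{\|\Pi_n(E)^Tf\|^2}{D_n}.\tag{3.2}$$
The upper bound $\mu_f(I_w)\lesssim P_n$ follows.

For the lower bound we dislocate the scale and apply (3.2) at a level $n'=n+j$. Split $\Sigma\setminus I_w$ according to the last level at which $E'$ shares its word with $E$. By (2.1) and the upper bound,
$$P_{n'}\lesssim\mu_f(I_w)+\sum_{k=n_0}^{n}P_k\,(D_k/D_{n'})^2.$$
By Lemma 3.1(2), $P_k\lesssim\theta^{n'-k}(D_{n'}/D_k)^2P_{n'}$. So the sum is $O(\theta^jP_{n'})$, and for a large fixed $j$ it can be absorbed on the left. Since $P_{n'}\approx P_n$ for this $j$, the proof is complete. ∎

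For $w$ of level $n$, define a probability measure on the infinite continuations of $w$ by
$$m^w(u)=\tfrac12\operatorname{tr}\big(\boldsymbol\mu(I_w)^{-1}\boldsymbol\mu(I_{wu})\big).$$

**Corollary 3.1.** *Let $|u|=k$ and $E\in I_{wu}$.*
1. *$m^w(u)\approx\|\Pi_{n,n+k}(E)\|^2D_n/D_{n+k}\lesssim\theta^k$.*
2. *$m^w(ua)\approx m^w(u)$ and $\mu(I_{wa})\approx\mu(I_w)$ for every admissible next symbol $a$.*
3. *$\mu(I_{wu})\le2\mu(I_w)m^w(u)$ and $m^w(uu')\le2m^w(u)m^{wu}(u')$.*
4. *$m^w(u)\approx m^{w'}(u)$ if $w$ and $w'$ have the same level and the same last symbol.*

*Proof.* Items (1) and (2) follow from Proposition 3.1 and Lemma 3.1(2). Item (3) follows from $\boldsymbol\mu(I_{wu})\le2m^w(u)\boldsymbol\mu(I_w)$.

For (4), choose $E\in I_{wu}$ and $E'\in I_{w'u}$ with the same itinerary after time $n$. Then $|p_j(E)-p_j(E')|\lesssim D_n/D_j$ for $j\ge n$. Put $h_j=\Pi_{n,j}(E')\Pi_{n,j}(E)^{-1}$. By §2.3 and Lemma 3.1(2),
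$$h_j^{-1}h_{j+1}=\pm I+O\big(\|\Pi_{n,j}(E)\|^2D_n/D_j\big)=\pm I+O(\theta^{j-n}).$$
So $h_j$ is bounded, and (1) gives (4). ∎

For each level $n$ and last symbol $a$, fix one such measure and call it $m_{n,a}$. We write $m$ when $n$ and $a$ are clear.

### 3.3. Fourier transform of a small piece

Given $R\ge2$, let $k=\lceil C_1\log R\rceil$ and $l=\lceil C_2\log R\rceil$, where $C_1$ and $C_2/C_1$ are sufficiently large constants.

**Proposition 3.2.** *Fix a level $n\ge n_0+l$, a string $v$ of length $l$, and a set $\mathcal U$ of continuations of $v$ of length $k$. Let $s\le1$. Suppose that for each $u\in\mathcal U$, the first prefix $u'$ with $\Lambda(u')\ge R$ satisfies $m(u')\le R^{-s}$. Then there is an even function $\Theta>0$ with*
$$\Theta(t)\approx\Theta(t')\ \text{ for }|t-t'|\le1,\qquad \int_{|t|\lesssim R}\Theta\lesssim R^{1-s},$$
*such that the following holds. For every $w$ of level $n$ ending with $v$, the restriction $\mu_w$ of $\mu$ to $\bigcup_{u\in\mathcal U}I_{wu}$ satisfies*
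$$|\hat\mu_w(tD(w))|^2\lesssim\mu(I_w)^2\,\Theta(t)\qquad(|t|\lesssim R).$$

*Proof.* **Step 1: a renormalized resolvent.** Number the $n$-blocks by $i\in\mathbb Z$, with $\mathcal B_n$ numbered $0$. Let $X_i(p)$ be $A(p)$ or $B(p)$ according to the type of block $i$. On $\ell^2(\mathbb Z,\mathbb C^2)$ define
$$(\mathcal L_p\mathbf v)_i=\mathbf v_{i+1}-X_i(p)\mathbf v_i.$$
We claim that for $z\in\mathcal O_w\setminus\Sigma$,
$$\|\mathcal L_{p_n(z)}^{-1}\|\lesssim1+\frac1{D(w)\operatorname{dist}(z,\Sigma)}.\tag{3.3}$$

The operator is injective because $z$ is not an eigenvalue of $H$. Let $\mathbf r\in\ell^2$. On block $i$, consider the solution of $(H-z)\psi=g$ with zero initial datum. By variation of constants, the map from $g$ to its final datum, written in the frame $\Phi_n$, is $\pm X_iJ$ times the transpose of the map from data to solutions. By Lemma 3.1 we can therefore choose $g$ on this block, of norm $\lesssim D_n^{-1/2}\|\mathbf r_i\|$, that produces the final datum $\Phi_n\mathbf r_i$. The resulting solution has norm $\lesssim D_n^{1/2}\|\mathbf r_i\|$ on the block.

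Do this on every block, and let $\Phi_n\mathbf v_i$ be the initial data of $(H-z)^{-1}g$. Then $\mathcal L\mathbf v=\mathbf r$, and
$$D_n^{1/2}\|\mathbf v\|\lesssim\|g\|/\operatorname{dist}(z,\Sigma)+D_n^{1/2}\|\mathbf r\|.$$
This proves (3.3).

Put $\mathcal G(p)=(\mathcal L_p^{-1})_{00}X_0(p)J$. By (3.1),
$$\langle f,(H-z)^{-1}f\rangle=\pm f^T\Pi_n(z)\,\mathcal G(p_n(z))\,\Pi_n(z)^Tf+f_0f_1.\tag{3.4}$$
The function $\mathcal G$ depends on $w$ only through its level and its last symbol.

**Step 2: comparison with a reference word.** Fix one word $w^\circ$ of level $n$ ending with $v$. Regard $\Pi=\Pi_n\circ z_w$ and $\Pi^\circ=\Pi_n\circ z_{w^\circ}$ as functions of $\xi$. On $I_{w^\circ}$ define the positive matrix measure
$$d\mathbf N=D(w^\circ)(\Pi^\circ)^{-1}\,d\boldsymbol\mu\,(\Pi^\circ)^{-T},$$
and transport it to the variable $\chi=\chi_{w^\circ}(\xi)$. By Proposition 3.1, $\operatorname{tr}\mathbf N$ gives the cylinder of any continuation $u$ a mass $\approx m(u)$.

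Let $|u|=k$. By (2.1) and (2.2) there is a cycle $\Gamma$ in the $\xi$-plane, of length $\lesssim1/\Lambda(u)$, whose images under $z_w$ and $z_{w^\circ}$ surround exactly $I_{wu}$ and $I_{w^\circ u}$. These images stay at distance $\gtrsim1/D(wu)$ and $\gtrsim1/D(w^\circ u)$ from $\Sigma$, respectively. By (3.3) and the resolvent identity, the values of $\mathcal G$ at $(\xi,\gamma_w(\xi))$ and $(\xi,\gamma_{w^\circ}(\xi))$ differ by $O(\theta^l\Lambda(u)^2)$ on $\Gamma$.

Integrate (3.4) for $w$ over $z_w(\Gamma)$ and sum over the two basis vectors $f$. Replace the first value of $\mathcal G$ by the second, and then use (3.4) for $w^\circ$. The result is
$$\mu(I_{wu})=\int_u\operatorname{tr}(F\,d\mathbf N)+O\big(\theta^l\Lambda(u)\mu(I_w)\big),\qquad F=\pm\frac{z_w'\,\Pi^T\Pi}{2z_{w^\circ}'D(w^\circ)}.\tag{3.5}$$
By Proposition 3.1 and Lemma 3.1(3), $F$ is holomorphic and $O(\mu(I_w))$ on a neighbourhood of fixed size of the support of $\mathbf N$. Its restriction to that support thus extends to a function on $\mathbb R$, with uniformly bounded support, whose Lipschitz norm is $O(\mu(I_w))$.

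**Step 3: conclusion.** Let $\mathbf N_{\mathcal U}$ be the restriction of $\mathbf N$ to the cylinders of $\mathcal U$. There are at most $C^k$ of them. The rescaled positions of $I_{wu}$ and $I_{w^\circ u}$ agree up to $O(\theta^k+\theta^l)$. By the choice of $C_1$ and $C_2$, (3.5) gives
$$|\hat\mu_w(tD(w))|=\Big|\int e^{-it\chi}\operatorname{tr}(F\,d\mathbf N_{\mathcal U})\Big|+O(R^{-1}\mu(I_w)).$$
Since $\int\|\hat F(t')\|^2(1+t'^2)\,dt'\lesssim\mu(I_w)^2$, Cauchy–Schwarz gives the stated bound with
$$\Theta(t)=R^{-2}+\int\frac{\|\hat{\mathbf N}_{\mathcal U}(t-t')\|^2}{1+t'^2}\,dt'.$$
By hypothesis and (2.1), $\operatorname{tr}\mathbf N_{\mathcal U}$ gives mass $\lesssim R^{-s}$ to every interval of length $1/R$. By Plancherel, the integral of $\|\hat{\mathbf N}_{\mathcal U}\|^2$ over any interval of length $R$ is $\lesssim R^{1-s}$. The bound on $\int\Theta$ follows. ∎

## 4. Distribution of the lengths

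### 4.1. The temporal distance function

Let $\gamma$ be a horizontal graph and $\kappa$ a vertical graph in the chart at time $j$. Define $\mathcal T_j(\gamma,\kappa)=\log|d\xi_{j+1}/d\xi_j|$, with the derivative taken along $\gamma$ at the point $\gamma\cap\kappa$. This is the real part of a bounded holomorphic function of $(\gamma,\kappa)$, on a uniform neighbourhood in the supremum norm.

Apart from an initial term, $\log D(w)=\sum_j\mathcal T_j(\gamma_j,\kappa_j)$. Here $\gamma_j$ is the image of the initial curve and $\kappa_j$ is the preimage of $\{\xi=0\}$. Each term, including the initial one, is determined up to $O(\theta^r)$ by the part of $w$ within distance $r$ of its time.

A past $\mathbf x$ and a compatible future $\mathbf y$ determine local unstable and stable manifolds $\gamma_j,\kappa_j$ at all times. Write $\mathcal T_j(\mathbf x,\mathbf y)$ for the resulting value. For pasts with the same last symbol, set
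$$\Delta(\mathbf x,\mathbf x';\mathbf y,\mathbf y')=\sum_{j\in\mathbb Z}\big[\mathcal T_j(\mathbf x,\mathbf y)-\mathcal T_j(\mathbf x',\mathbf y)-\mathcal T_j(\mathbf x,\mathbf y')+\mathcal T_j(\mathbf x',\mathbf y')\big].$$

**Lemma 4.1.** *There is a Hölder function $\mathcal A$ on $\Omega_\lambda$ with the following property. For a string $e$, put $S(e)=\sum_{j<|e|}(-1)^j\mathcal A(T^jp)$, where $p$ is a chosen point with itinerary $e$. If $\mathbf x\ne\mathbf x'$, $\mathbf y\neq\mathbf y'$, and $e$ is the maximal middle string common to the four sequences, then*
$$\Delta=\mathfrak a\,(S(e)+O(1)),\qquad|\mathfrak a|\approx1/\Lambda(e).$$
*Moreover, $\mathcal A(p_*)\ne\mathcal A(Tp_*)$ for a point $p_*$ of period two.*

*Proof.* Let $e$ occupy the times $0,\dots,q$. The terms with $j<0$ or $j\ge q$ contribute $O(1/\Lambda(e))$ in total, since the relevant graphs are that close at the ends of $e$ and contract further.

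For $0\le j<q$, put $\delta\gamma_j=\gamma_j'-\gamma_j$ and $\delta\kappa_j=\kappa_j'-\kappa_j$, where the primes refer to $\mathbf x'$ and $\mathbf y'$. Distinct local unstable manifolds are disjoint, also as complex discs, so $\delta\gamma_j$ has no zeros. The graph transform gives
$$\delta\gamma_{j+1}(\xi)=\delta\gamma_j(\xi^-)\,k_j(\xi).$$
Here $\xi^-$ is the coordinate of the preimage, and the nonvanishing factor $k_j$ depends in a Lipschitz way on the two graphs. Bounded distortion has two consequences.

- $|\delta\gamma_j|\approx1/\Lambda(e_0\cdots e_j)$.
- For $r\le j$, the profile $\delta\gamma_j/\delta\gamma_j(0)$ is determined up to $O(\theta^r)$ by $e_{j-r},\dots,e_j$.

The same holds for $\delta\kappa_j$ with time reversed.

By Taylor's formula, the $j$-th term of $\Delta$ is
$$\Delta_j=D_\gamma D_\kappa\mathcal T_j(\delta\gamma_j,\delta\kappa_j)+O\big(\|\delta\gamma_j\|\,\|\delta\kappa_j\|\,(\|\delta\gamma_j\|+\|\delta\kappa_j\|)\big).$$
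Let $\mathfrak a_j$ be the signed area of the quadrilateral bounded by the four graphs. Up to the same error, it equals $\delta\gamma_j\,\delta\kappa_j$, evaluated at a corner, times a nonvanishing smooth function of $(\gamma_j,\kappa_j)$. Also $|\mathfrak a_j|\approx1/\Lambda(e)$.

So $\Delta_j/\mathfrak a_j$ is bounded. For $r\le\min(j,q-j)$, it is determined up to $O(\theta^r)$ by the symbols within distance $r$ of $j$. Letting $r\to\infty$ defines $\mathcal A$. Since $\mathfrak a_j=(-1)^j\mathfrak a_0$, summation gives the formula.

For the last assertion we use Appendix A. Near a point $p_*$ of period two there are analytic coordinates in which
$$T^2(\xi,\zeta)=(L\xi,\zeta/L),\qquad L=L(\xi\zeta)=L_0(1+\beta\xi\zeta+\cdots),\qquad L_0>1,\quad\beta\ne0.$$
Take two fixed pasts that enter this chart and two fixed futures that leave it, joined by $n$ periods of $p_*$. The two unstable curves cross the stable axis at $\zeta_1\ne\zeta_1'$. The two stable curves cross the unstable axis at $\xi_1\neq\xi_1'$.

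The product $\xi\zeta$ is invariant. On the orbit joining $\zeta_1$ to $\xi_1$ it equals $\xi_1\zeta_1L_0^{-n}+O(nL_0^{-2n})$. The logarithm of the expansion along the unstable curve is therefore
$$n\log L_0+2n\beta\,\xi_1\zeta_1L_0^{-n}+O(n^2L_0^{-2n}).$$
The terms outside the chart, and the boundary terms caused by the change of chart, have mixed difference $O(L_0^{-n})$. Hence $|\Delta/\mathfrak a|\approx n$ for large $n$. On the other hand, $|S(e)|=n|\mathcal A(p_*)-\mathcal A(Tp_*)|+O(1)$. ∎

**Lemma 4.2.** *There is $Q$ with the following property. Let $\mathbf x\ne\mathbf x'$ have a nonempty maximal common suffix $e$. Fix $\mathbf y_0$, and let $\mathbf y$ be distributed according to one of the measures $m_{n,a}$, where $a$ is the last symbol of $e$. Then the law $\varrho$ of $\Delta(\mathbf x,\mathbf x';\mathbf y,\mathbf y_0)$ is $Q$-perfect, and its support has diameter $\rho$ with $1/\Lambda(e)\lesssim\rho\lesssim1$.*

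*Proof.* Call this function $F(\mathbf y)$, so that $F(\mathbf y)-F(\mathbf y')=\Delta(\mathbf x,\mathbf x';\mathbf y,\mathbf y')$. Put $r(u)=(1+|S(eu)|)/\Lambda(eu)$. Adding a symbol changes $S$ by $O(1)$. Hence $r(ua)\approx r(u)$ and $r(uu')\lesssim(1+|u'|)\theta^{|u'|}r(u)$. By Lemma 4.1, $F$ oscillates by $O(r(u))$ on the cylinder $u$.

We claim that each cylinder $u$ contains two subcylinders of bounded depth such that any value of $F$ on one differs from any value on the other by $\gtrsim r(u)$. If $|S(eu)|$ exceeds a large constant, go to the next branching and apply Lemma 4.1. Otherwise, first extend $u$ by a string of bounded length that leads to $p_*$ and follows it until $|S|$ exceeds that constant. This proves the claim, and it also gives $\rho\approx r(\emptyset)$.

Let $K_0$ be a large constant, and let $\delta$ be small compared with $\rho/K_0$. Partition the futures into the first cylinders $u$ with $r(u)\le K_0\delta$. Suppose such a cylinder meets $F^{-1}B(t,\delta)$. Then $F$ maps it into $B(t,CK_0\delta)$. By the claim, one of its subcylinders of bounded depth misses $F^{-1}B(t,\delta)$. By Corollary 3.1(2), that subcylinder carries a fixed fraction of its mass. Summing gives $\varrho(B(t,\delta))\le(1-c)\varrho(B(t,CK_0\delta))$. ∎

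### 4.2. Almost uniform distribution

Let $h=\lceil C_3\log R\rceil$, with $C_3$ so large that $\theta^{h/2}\le R^{-4}$.

**Proposition 4.1.** *For every $\varepsilon>0$ there are $K$ and $C$ with the following property. Let $l\ge h$ and $n_0+l+3Kh\le n\le R$. For each string $v$ of length $l$, let $B_v$ be a union of intervals of length $1/R$ with $|B_v|\le b$. Write $v(w)$ for the last $l$ symbols of $w$. Then*
$$\sum\big\{\mu(I_w):\ w\text{ has level }n,\ \log D(w)\in B_{v(w)}\big\}\le CR^{\varepsilon}b^{1/2}.$$

*Proof.* Write $w=w_0\,x_1y_1c_1\cdots x_Ky_Kc_K$. Here $c_K=v$, and the other strings after $w_0$ have length $h$. By Corollary 3.1(3) and (4),
$$\mu(I_w)\le C^K\mu(I_{w_0})\prod_{i=1}^Km(x_i)\,m(y_i)\,m(c_i).$$
Fix $w_0$, all the $c_i$, and the last symbols of all the $x_i$ and $y_i$. The factors $\mu(I_{w_0})\prod m(c_i)$ sum to at most $C^K$ over these choices. It is thus enough to bound the mass of $\{\log D(w)\in B_v\}$ under the remaining product of sub-probability measures.

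Extend each $x_i$ to a past $\mathbf x_i$ by a fixed rule. Regard $y_i$ as the beginning of a future $\mathbf y_i$ distributed according to $m$. Up to $O(\theta^{h/2})$, each term of $\log D(w)$ depends on at most two adjacent strings. Therefore
$$\log D(w)=\text{const}+\sum_{i=1}^K\big[\Delta(\mathbf x_i,\mathbf x_i^0;\mathbf y_i,\mathbf y_i^0)+\phi_i(x_i)+\phi_i'(y_i)\big]+O(R^{-2})$$
for fixed reference sequences $\mathbf x_i^0,\mathbf y_i^0$ and some functions $\phi_i,\phi_i'$. Let $\pi_i$ be the law of the $i$-th bracket, and let $\pi=\pi_1*\cdots*\pi_K$. Cauchy–Schwarz in $\mathbf y_i$ gives
$$|\hat\pi_i(\tau)|^2\le\sum_{x,x'}m(x)m(x')\,|\hat\varrho_{x,x'}(\tau)|,$$
where $\varrho_{x,x'}$ is the law of $\Delta(\mathbf x,\mathbf x';\cdot,\mathbf y_i^0)$.

By Corollary 3.1(1) and (3), the strings $x$ ending with a prescribed string of length $j$ have total mass $\lesssim\theta^j$. So the pairs that are equal, or whose common suffix $e$ has $\Lambda(e)>R^\varepsilon$, have mass $\lesssim R^{-c\varepsilon}$. For every other pair, Lemma 4.2 and Theorem 2.1 give
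$$\int_{|\tau|\le R}|\hat\varrho_{x,x'}|^K\lesssim R^{2\varepsilon}$$
once $K$ is large. Take also $K\ge1/(c\varepsilon)$. By Jensen's inequality $\int_{|\tau|\le R}|\hat\pi_i|^{2K}\lesssim R^{2\varepsilon}$, and by Hölder's inequality $\int_{|\tau|\le R}|\hat\pi|^2\lesssim R^{2\varepsilon}$.

Thus $\|\pi\|_R\lesssim R^{2\varepsilon}$. By Cauchy–Schwarz, the $1/R$-neighbourhood of any translate of $B_v$ has $\pi$-mass $\lesssim R^\varepsilon b^{1/2}$. ∎

## 5. Proof of Theorem 1.2

Choose $0<s_1<d_*(\mu)$ and $0<s_2<d_*(\eta)$ with $\sigma:=s_1+s_2-1>0$. Let $K$ be given by Proposition 4.1 for $\varepsilon=\sigma/8$. For an integer $N$, put
$$R=2^{c_0N},\qquad r=2^{-N}R,$$
where $c_0>0$ is a small constant.

Partition $\Sigma$ into the sets $I_w$ at which $D(w)$ first reaches $1/r$. Their levels satisfy $n\approx N$. Let $k,l$ be as in §3.3, enlarging $C_2$ so that $l\ge h$. For small $c_0$ and large $N$, Proposition 4.1 applies at all these levels.

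**Step 1: good sets.** There is a constant $C'$, independent of $c_0$, such that strings $u$ with $\Lambda(u)\approx R$ have length in $[c_0n/C',C'c_0n]$. Enlarging $C_1$ and $C_2$, and then fixing $c_0$, we may assume that $k,l>C'c_0n+1$.

Say that $E$ satisfies $(\mathcal C_j)$ if $m(u)\le\Lambda(u)^{-s_1}$ for every initial string $u$ of its itinerary after time $j$ whose length lies in $[c_0j/C',C'c_0j]$. Here $m=m_{j,a}$, and $a$ is the symbol of $E$ at time $j$.

We claim that $\mu$-a.e. $E$ satisfies $(\mathcal C_j)$ for all large $j$. Let $w$ denote its word of level $j$. For each length of $u$, the energies with $m(u)>j^3\mu(I_{wu})/\mu(I_w)$ have mass at most $j^{-3}$. By Borel–Cantelli we may disregard them. By (2.1) and Corollary 3.1(2),
$$\mu(I_w)\approx\mu\big(B(E,1/D(w))\big)\qquad(E\in I_w).\tag{5.1}$$
The claim now follows from $s_1<d_*(\mu)$.

Fix $j_0$. Let $G_N$ be the set of energies satisfying $(\mathcal C_j)$ for $j_0\le j\le n$, where $n$ is the level of their word in the $N$-th partition. The sets $G_N$ decrease, and $\mu(\bigcap_N G_N)\to1$ as $j_0\to\infty$. For $w$ in the partition, $G_N\cap I_w$ is either empty or equal to $\bigcup_{u\in\mathcal U}I_{wu}$, where $\mathcal U$ depends only on $n$ and $v(w)$. Proposition 3.2 applies to $\mathcal U$ with $s=s_1$.

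Let $\eta'$ be the restriction of $\eta$ to a set on which the inequality defining $d_*$ holds uniformly, with $s=s_2$ and $c=c_0/2$. Such sets exhaust $\eta$. Partition $\mathbb R$ into intervals $Y$ of length $r$, and put $\eta_Y=\eta'|_Y$. For large $N$, $\eta_Y$ gives mass $\lesssim R^{-s_2}\eta(3Y)$ to every interval of length $2^{-N}$. When $\eta_Y\neq0$, the function $\Xi(t)=|\hat\eta_Y(t/r)|^2/\eta(3Y)^2$ therefore satisfies
$$\int_{|t|\lesssim R}\Xi\lesssim R^{1-s_2}.$$

**Step 2: one frequency band.** Let $\vartheta$ be a Schwartz function with $\hat\vartheta=1$ on $[-1,1]$ and $\hat\vartheta=0$ outside $[-2,2]$. Put $\vartheta_N=2^N\vartheta(2^N\cdot)$ and $\Psi_N=\vartheta_N-\vartheta_{N-1}$. Let $\mu_w=\mu|_{G_N\cap I_w}$ and $b_w=1/(rD(w))\approx1$.

The measure $\mu_w*\eta_Y$ is supported in an interval of length $O(r)$. By Cauchy–Schwarz, Plancherel and Proposition 3.2,
$$\|\mu_w*\eta_Y*\Psi_N\|_1\lesssim\mu(I_w)\,\eta(3Y)\big(\mathcal J(b_w)^{1/2}+R^{-1}\big),\qquad \mathcal J(b)=\int_{|t|\approx R}\Theta(bt)\,\Xi(t)\,dt.$$
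The function $\mathcal J$ depends only on $n$, $v(w)$ and $Y$. Integrating first in $b$,
$$\int_{b\approx1}\mathcal J(b)\,db\lesssim R^{-1}R^{1-s_1}R^{1-s_2}=R^{-\sigma}.$$
Also $\mathcal J(b)\approx\mathcal J(b')$ when $|b-b'|\le1/R$. So $\mathcal J(b_w)\le R^{-\sigma/2}$ unless $\log D(w)$ lies in a union of $1/R$-intervals of total length $\lesssim R^{-\sigma/2}$. This union depends only on $n$, $v(w)$ and $Y$.

By Proposition 4.1, for each $Y$ the exceptional words have total mass $\lesssim NR^{-\sigma/8}$. For them we use the trivial bound $\|\mu_w*\eta_Y*\Psi_N\|_1\lesssim\mu(I_w)\eta(Y)$. Summing over $w$ and $Y$, the measure $\varsigma_N=\mu|_{G_N}*\eta'$ satisfies
$$\|\varsigma_N*\Psi_N\|_1\lesssim N2^{-c_0\sigma N/8}.\tag{5.2}$$

**Step 3: summation.** We have
$$\varsigma_N*\vartheta_N-\varsigma_{N-1}*\vartheta_{N-1}=\varsigma_N*\Psi_N-(\varsigma_{N-1}-\varsigma_N)*\vartheta_{N-1}.$$
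The first terms on the right are summable in $L^1$ by (5.2). The second terms are summable because the positive measures $\varsigma_N$ decrease. Hence $\varsigma_N*\vartheta_N$ converges in $L^1$, and its limit $\mu|_{\bigcap G_N}*\eta'$ is absolutely continuous. Letting $j_0\to\infty$ and $\eta'\uparrow\eta$ finishes the proof. ∎

## 6. Proof of the main theorem

### 6.1. Spreading of solutions at weak coupling

**Lemma 6.1.** *There is an absolute constant $C_0$ with the following property. For each $k\ge5$ and all sufficiently small $\lambda$, every solution at an energy in $\Sigma_\lambda$ satisfies*
$$\|\psi\|^2_{\mathcal B_n}\le C_0\varphi^{-k}\|\psi\|^2_{\mathcal B_{n+k}}\qquad(n\ge4).$$

*Proof.* In this proof $\lambda\le1$ and all constants are absolute. It suffices to treat real solutions. Let $A=M_n$ and $B=M_{n+1}$. By Cayley–Hamilton, every word in $A^{\pm1},B^{\pm1}$ is a linear combination of $I,B,AB,BAB$ whose coefficients are polynomials in the bounded traces (compare [IT]).

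Let $Q$ be the Gram form of $s_n$, and put
$$q(v)=Q(v)+Q(Bv)+Q(ABv)+Q(BABv).$$
Then $A^{\pm1}$ and $B^{\pm1}$ are bounded in the norm $q^{1/2}$. The Gram form of any $n$-block is $\lesssim q$, and that of $s_{n+4}$ is $\ge q$. Let $v_1,\dots,v_F$, with $F\approx\varphi^k$, be the initial data of $\psi$ on the $n$-blocks in $\mathcal B_{n+k}$. It suffices to prove
$$\max_iq(v_i)\le CF^{-1}\sum_iq(v_i).\tag{6.1}$$

In $q$-orthonormal coordinates, $(A,B)$ stays in a fixed compact subset of $\mathrm{SL}(2,\mathbb R)^2$. As $k$ is fixed, it is enough to prove (6.1) for limits of such pairs as $\lambda\to0$.

A limit pair has commutator trace $2$, so it has a common complex eigenvector. Neither matrix is hyperbolic, since otherwise two consecutive half-traces would eventually exceed $1$ in modulus. If the common eigenvector is not real, both matrices are diagonal in a common basis. If it is real, both are unipotent up to sign. In either case
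$$A=\pm e^{aX},\qquad B=\pm e^{bX},\qquad \|X\|=1,\quad\det X\ge0,\quad|a|,|b|\le C.$$

The Fibonacci word is balanced, so $v_i=\pm e^{(\rho i+O(1))X}v_1$ for some $|\rho|\le C$. The function $t\mapsto\|e^{tX}v_1\|^2$ changes by a bounded factor over bounded distances. It is nonnegative, and it is either a quadratic polynomial or of the form $c_1+c_2\cos(c_3t+c_4)$. On any interval, its maximum is thus at most an absolute constant times its mean. This gives (6.1). ∎

**Lemma 6.2.** *For each $\varepsilon>0$ there is $c>0$ such that, for all small $\lambda$, the number of admissible strings of length $k$ with $\Lambda(u)\ge\varphi^{(1+\varepsilon)k}$ is at most $C_\lambda\varphi^{(1-c)k}$.*

*Proof.* The exponential growth rate of this number is at most the largest entropy of an invariant measure on $\Omega_\lambda$ with unstable exponent at least $(1+\varepsilon)\log\varphi$. If the lemma fails, there are such measures $\mathfrak m_i$, with $\lambda_i\to0$, whose entropies have lower limit at least $\log\varphi$. Their supports are uniformly bounded. Let $\mathfrak m$ be a weak limit.

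Entropy is upper semicontinuous for $C^\infty$ maps [N], and so is the top Lyapunov exponent of $DT$. Hence $\mathfrak m$ has entropy at least $\log\varphi$ and top exponent at least $(1+\varepsilon)\log\varphi$.

The bounded orbits of $S_0$ are the image of a torus under $(a,b)\mapsto(\cos(a+b),\cos b,\cos a)$. This map semiconjugates $(a,b)\mapsto(b,a+b)$ to $T$. Haar measure is the unique measure of maximal entropy $\log\varphi$ on the torus, so $\mathfrak m$ is its image. Since $|\det DT|=1$, the exponents of $\mathfrak m$ are $\log\varphi$, $0$ and $-\log\varphi$. This is a contradiction. ∎

### 6.2. Proof of Theorem 1.1

By Corollary 3.1, $\mu(I_{wu})/\mu(I_w)\lesssim\theta^{|u|}$. With (2.1) and (5.1), this gives
$$\inf_\omega d_*(\mu_{\lambda,\omega})>0\qquad\text{for every }\lambda>0.\tag{6.2}$$

Next fix $\varepsilon>0$. Take $c$ from Lemma 6.2 and put $\varepsilon'=\min(\varepsilon,c/2)$. By Lemma 3.1(1) and Corollary 3.1(1),
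$$m^w(u)\approx\sup_\psi\frac{\|\psi\|^2_{\mathcal B_n}}{\|\psi\|^2_{\mathcal B_{n+|u|}}},$$
where $w$ has level $n$ and $\psi$ runs over the solutions at an energy in $I_{wu}$. Iterating Lemma 6.1 with a large fixed $k$ shows that, for small $\lambda$,
$$\mu(I_{wu})/\mu(I_w)\le2m^w(u)\le C_\lambda\varphi^{-(1-\varepsilon')|u|}.$$

Consider the energies whose symbols at times $n+1,\dots,n+k$ form one of the strings counted in Lemma 6.2. By the last bound, they have mass at most $C_\lambda\varphi^{-ck/2}$. For any $c'>0$ this is summable over all $n$ and all $k\ge c'n$. By Borel–Cantelli, for $\mu$-a.e. $E$, all large $n$ and all $k\ge c'n$,
$$\mu(I_{wu})/\mu(I_w)\le C_\lambda\Lambda(u)^{-(1-\varepsilon)/(1+\varepsilon)},$$
where $w$ and $wu$ are the words of $E$ of levels $n$ and $n+k$. By (5.1),
$$\inf_\omega d_*(\mu_{\lambda,\omega})\to1\qquad\text{as }\lambda\to0.\tag{6.3}$$

Choose $\lambda_*$ so that the infimum in (6.3) exceeds $1/2$ for $\lambda<\lambda_*$. Theorem 1.2 then gives part (1). Part (2) follows from (6.2), (6.3) and Theorem 1.2. ∎

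## Appendix A. The Birkhoff coefficient at a point of period two

Choose $b>1$ with
$$\frac{\lambda^2}4=\frac{(b-1)^2(4b^2+2b-1)}{(2b-1)^2},$$
and put $a=b/(2b-1)$. The sequence $x_{2n}=a$, $x_{2n+1}=b$ solves $x_{n+1}+x_{n-2}=2x_nx_{n-1}$. It defines an orbit of period two in $\Omega_\lambda$. Since $T^2$ is analytic and preserves area, Moser's theorem [Mo] gives coordinates in which
$$T^2(\xi,\zeta)=(L\xi,\zeta/L),\qquad L=L_0(1+\beta\xi\zeta+\cdots).$$
We show that $\beta\ne0$.

For a nearby orbit, write $X_n=x_{2n}$ and $Y_n=x_{2n+1}$. The recursion gives
$$Y_{n+1}+Y_{n-1}=(2Y_n-1)(X_{n+1}+X_n),\qquad Y_{n+1}-Y_{n-1}=(2Y_n+1)(X_{n+1}-X_n).$$
The equation of $S_\lambda$ reads
$$(X_{n+1}+X_n)^2=q(Y_n)^2-\frac{1+Y_n}{1-Y_n}(X_{n+1}-X_n)^2,\qquad q(y)^2=2(1+y)+\frac{\lambda^2}{2(1-y)},$$
with $q(b)=2a$. Therefore
$$Y_{n+1}+Y_{n-1}=g(Y_n)+h(Y_n)(Y_{n+1}-Y_{n-1})^2+O\big((Y_{n+1}-Y_{n-1})^4\big),\tag{A.1}$$
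where
$$g(y)=(2y-1)q(y),\qquad h(y)=-\frac{(2y-1)(1+y)}{2q(y)(1-y)(2y+1)^2}.$$

Let $g_j,h_j$ be the Taylor coefficients of $g,h$ at $b$. Then
$$\tau:=L_0+L_0^{-1}=g_1=\frac{8b^2-2b+1}{2b-1}>2.$$
Put $\delta=L_0-L_0^{-1}$. Since $a\ne b^2$, the pair $(Y_{n-1},Y_n)$ is a local coordinate system on $S_\lambda$. After rescaling $\xi$ and $\zeta$ we may therefore write
$$Y=b+\xi+\zeta+c_1\xi^2+c_1'\zeta^2+c_2\xi\zeta+\cdots.$$
The quadratic terms of (A.1) give
$$c_1=c_1'=\frac{g_2+h_0\delta^2}{(\tau-2)(\tau+1)},\qquad c_2=\frac{2(g_2-h_0\delta^2)}{2-\tau}.$$
The coefficient of $\xi^2\zeta$ gives
$$\delta\beta=2g_2(c_1+c_2)+3g_3-2h_0\delta^2\tau c_1-h_1\delta^2.\tag{A.2}$$

Expanding $g$ and $h$, we find
$$g_2=\frac{32b^4-80b^3+82b^2-27b+3}{4b(1-b)(2b-1)},$$
$$g_3=\frac{128b^6-416b^5+600b^4-450b^3+197b^2-42b+3}{8b^2(1-b)^2(2b-1)},$$
$$h_0=-\frac{(2b-1)^2(1+b)}{4b(1-b)(2b+1)^2},\qquad \frac{h_1}{h_0}=\frac2{2b-1}+\frac1{1+b}-\frac{4b-1}{2b}+\frac1{1-b}-\frac4{2b+1}.$$
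Over the common denominator $8b^2(1-b)^2(4b^2-1)(8b^2-6b+3)$, the right side of (A.2) has numerator $512\,b^2(1-b)^4(4b^2+2b-1)$. Thus
$$\delta\beta=\frac{16\lambda^2}{(2b+1)(\tau-2)}\ne0.$$
As a check, $b=2$ gives $\tau=29/3$, $g_2=-149/24$, $g_3=529/32$, $h_0=27/200$, $h_1=-1377/4000$, and $\delta\beta=1216/345$.

## References

[AJ] A. Avila, S. Jitomirskaya, *Hölder continuity of absolutely continuous spectral measures for one-frequency Schrödinger operators*, Comm. Math. Phys. 301 (2011).

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[Can] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).

[Cas] M. Casdagli, *Symbolic dynamics for the renormalization map of a quasiperiodic Schrödinger equation*, Comm. Math. Phys. 107 (1986).

[DEGT] D. Damanik, M. Embree, A. Gorodetski, S. Tcheremchantsev, *The fractal dimension of the spectrum of the Fibonacci Hamiltonian*, Comm. Math. Phys. 280 (2008).

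[DG09] D. Damanik, A. Gorodetski, *Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian*, Nonlinearity 22 (2009).

[DG11] D. Damanik, A. Gorodetski, *Spectral and quantum dynamical properties of the weakly coupled Fibonacci Hamiltonian*, Comm. Math. Phys. 305 (2011).

[DGS] D. Damanik, A. Gorodetski, B. Solomyak, *Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian*, Duke Math. J. 164 (2015).

[DGY] D. Damanik, A. Gorodetski, W. Yessen, *The Fibonacci Hamiltonian*, Invent. Math. 206 (2016).

[DL] D. Damanik, D. Lenz, *Uniform spectral properties of one-dimensional quasicrystals, I*, Comm. Math. Phys. 207 (1999).

[HK] S. Hurder, A. Katok, *Differentiability, rigidity and Godbillon–Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990).

[IT] B. Iochum, D. Testard, *Power law growth for the resistance in the Fibonacci model*, J. Stat. Phys. 65 (1991).

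[JL] S. Jitomirskaya, Y. Last, *Power-law subordinacy and singular spectra, I*, Acta Math. 183 (1999).

[Kh] O. Khalil, *Exponential mixing via additive combinatorics*, arXiv:2305.00527.

[KKL] R. Killip, A. Kiselev, Y. Last, *Dynamical upper bounds on wavepacket spreading*, Amer. J. Math. 125 (2003).

[Le] G. Leclerc, *Fourier decay of equilibrium states and the Fibonacci Hamiltonian*, preprint (2025).

[LYZ] X. Li, J. You, Q. Zhou, *Exact local distribution of the absolutely continuous spectral measure*, arXiv:2407.09278.

[Mo] J. Moser, *The analytic invariants of an area-preserving mapping near a hyperbolic fixed point*, Comm. Pure Appl. Math. 9 (1956).

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[PT] J. Palis, F. Takens, *Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations*, Cambridge Univ. Press, 1993.

[RS] E. Rossi, P. Shmerkin, *On measures that improve $L^q$ dimension under convolution*, Rev. Mat. Iberoam. 36 (2020).

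[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

[S87] A. Sütő, *The spectrum of a quasiperiodic Schrödinger operator*, Comm. Math. Phys. 111 (1987).

[S89] A. Sütő, *Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian*, J. Stat. Phys. 56 (1989).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
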